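\documentclass[11pt]{article}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\AC}{\mathrm{AC}^0}
\newcommand{\IP}{\mathrm{IP}}
\newcommand{\cc}{\mathrm{cc}}
\newcommand{\MOD}{\mathrm{MOD}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\sr}{\operatorname{sr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{On Rigidity and Lower Bounds for the\\ Communication Polynomial Hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The known lower bounds for $\AC$ circuits break down once the circuit may read
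arbitrary functions of each half of its input. Such circuits define the
polynomial hierarchy $\mathrm{PH}^{\cc}$ of communication complexity, and
finding an explicit function outside it has been open since 1986. We show that
Inner Product is such a function, by proving a rigidity bound of the kind
Razborov asked for. Over any field of characteristic other than two, a matrix
that agrees with the $2^n\times2^n$ Walsh--Hadamard matrix on $51\%$ of its
entries has rank $2^{\Omega(\sqrt n)}$. The exponent is optimal up to a
logarithmic factor.

It follows that Inner Product requires cost $\Omega(n^{1/(2d)})$ at level $d$
of $\mathrm{PH}^{\cc}$, and Arthur--Merlin communication $\Omega(\sqrt n)$. We
also obtain exponential lower bounds for $\AC[p]$ circuits over symmetric and
threshold gates, and for the Chopping Game with rectangles in place of
literals. All of these bounds rest on one recent theorem, the existence of
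Euclidean flats in the asymptotic spectrum of tensors. We cite it from an
unrefereed preprint of OpenAI and do not reprove it.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

Parity can be shown to lie outside $\AC$ by random restrictions \cite{Has86},
by polynomial approximation \cite{Raz87,Smo87}, or by descending from the
output gate \cite{GRSS23,KR26,Kor26}. Each of these proofs uses the fact that
the circuit reads literals. Much less is known when the circuit reads richer
functions of its input. Karde\c{s} and Rossman \cite{KR26} point to Inner
Product against $\AC\circ\mathrm{XOR}$ as a problem that calls for new
techniques. G\"o\"os, Riazanov, Sofronova and Sokolov \cite{GRSS23} and Korten
\cite{Kor26} name a more general target for top-down methods, the communication
polynomial hierarchy. This paper is about the more general target.

\subsection{Communication circuits and rigidity}

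Split the input into halves $x,y\in\{0,1\}^n$, and let a circuit read the
indicator of any rectangle $R\times R'$, or its complement. Alternating
circuits of depth $d$ and fan-in $2^c$ over these inputs are the
$\Sigma_d^{\cc}$ and $\Pi_d^{\cc}$ protocols of cost $c$. The class
$\mathrm{PH}^{\cc}$ of Babai, Frankl and Simon \cite{BFS86} consists of the
functions for which $d$ can be constant and $c$ polylogarithmic in $n$. No
explicit function has been shown to lie outside $\Sigma_2^{\cc}$, or even
outside the smaller Arthur--Merlin class; see \cite{GPW18}. The standard
candidate is
\[
 \IP_n(x,y)=\ip xy \bmod 2 .
\]

Razborov \cite{Raz89,Wun12} reduced the question to matrix rigidity. A function
in $\mathrm{PH}^{\cc}$ agrees, on $99\%$ of its inputs, with a matrix of rank
$2^{(\log n)^{O(1)}}$ over any fixed finite field. It therefore suffices to
find an explicit $2^n\times 2^n$ matrix that is far in Hamming distance from
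every matrix of this rank. The classical constructions \cite{Fri93,SSS97} reach
rank only $O(n)$ when a constant fraction of the entries may change.

\subsection{Our results}

\paragraph{The theorem we rely on.}
Our proofs have one ingredient that is not elementary, stated as
Theorem~\ref{thm:flat} below. It says that Strassen's asymptotic spectrum
contains points that charge each wire of a tensor network in proportion to its
length in the Euclidean plane. It is the two-dimensional case of Theorem~1.2 in
a recent preprint of OpenAI \cite{OAI26}. We take its statement from Tomar
\cite{Tom26}, who adopts it as ``Hypothesis~F''. We have neither checked its
proof nor found an independent one. \emph{Every lower bound in this paper
depends on it}, and a reader who regards it as unconfirmed should read our
results as conditional on it.

\paragraph{Rigidity.}
Let $H_n$ be the Walsh--Hadamard matrix, $H_n[x,y]=(-1)^{\ip xy}$.

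\begin{theorem}[Rigidity of the Walsh--Hadamard matrix]
\label{thm:main-rigidity}
Let $n\ge26$, and let $L$ be a $2^n\times2^n$ matrix over a field of
characteristic other than two.
\begin{enumerate}[(i)]
\item If $26\le\lambda\le n$ and $L$ differs from $H_n$ in at most a
$2^{-\lambda}$ fraction of the entries, then
$\log\rank L\ge\frac1{20}\sqrt{\lambda n}$.
\item If $\delta>0$ and $L$ agrees with $H_n$ in at least a $\frac12+\delta$
fraction of the entries, then
$\log(1+\rank L)\ge\frac1{50}\delta^2\sqrt n$.
\end{enumerate}
\end{theorem}

Alman and Williams \cite{AW17} showed that changing a $2^{-\lambda}$ fraction
of the entries can lower the rank of $H_n$ to $2^{O(\sqrt{\lambda n}\log n)}$.
Part~(i) thus determines the logarithm of the rank up to a factor $O(\log n)$
throughout its range. In characteristic two, where $H_n$ has rank one, inner
product modulo $3$ gives an explicit rigid Boolean matrix
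(Corollary~\ref{cor:boolean}).

\paragraph{Communication lower bounds.}
The separation holds on average and for a larger class of circuits.

\begin{theorem}[Communication circuits]
\label{thm:main-circuits}
Fix $d\ge1$ and an odd prime $p$. Let $C$ be an $\AC[p]$ circuit of depth $d$
and fan-in $m$, each of whose inputs is a function of $(x,y)$ with randomized
communication complexity at most $b$. If $C$ agrees with $\IP_n$ on at least
two thirds of all pairs $(x,y)$, then
\[
 b\,(\log m)^d=\Omega(\sqrt n).
\]
In particular, $\IP_n$ requires $\Sigma_d^{\cc}$ cost $\Omega(n^{1/(2d)})$, and
$\IP\notin\mathrm{PH}^{\cc}$.
\end{theorem}

Since $\IP$ lies in $\oplus\mathrm P^{\cc}\subseteq\mathrm{PSPACE}^{\cc}$, this
separates $\mathrm{PH}^{\cc}$ from $\mathrm{PSPACE}^{\cc}$. The case $d=1$ gives
an $\Omega(\sqrt n)$ bound on Arthur--Merlin communication, within a
logarithmic factor of the protocol of Aaronson and Wigderson \cite{AW09}. The
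theorem also covers circuits whose bottom layer consists of parity gates,
$\MOD_6$ gates, arbitrary symmetric gates, or threshold gates with arbitrary
weights.

\paragraph{Approximating the swap.}
Both theorems come from a statement about the operator $S$ that exchanges the
two factors of $K^N\otimes K^N$. Suppose that $S=A+B$, where $A$ is a sum of
$r$ product operators and $B$ has rank at most $2^{-\lambda}N^2$. We prove that
$\log r=\Omega(\sqrt{\lambda\log N})$ for $24\le\lambda\le\log N$
(Theorem~\ref{thm:swap}).

To see why, draw $S$ as two crossing wires in a rectangle of height $1$ and
small width $w$, with the inputs at the bottom. Compared with two vertical
wires, the crossing costs an extra amount of order $w^2\log N$. The operator
$A$ needs only a short horizontal wire, which costs $w\log r$. The operator $B$
can be routed through a bottleneck on the axis of the rectangle. The detour to
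the axis is again of order $w^2\log N$, and the bottleneck saves $\lambda/2$.
For $w$ of order $\sqrt{\lambda/\log N}$ the saving pays for the detour, and so
$A$ must account for the cost of the crossing.

Rigidity enters when we regard $H_n$ as a \emph{diagonal operator} on
$K^N\otimes K^N$, with $N=2^n$. A low-rank matrix then becomes a short sum of
product operators, and a sparse error becomes an operator of low rank. Three
applications of this diagonal operator, interleaved with product operators,
perform the swap.

\subsection{Related work}

The general-purpose rigidity bound for explicit $N\times N$ matrices at rank
$r$ is $\Omega(\frac{N^2}{r}\log\frac Nr)$ changed entries \cite{Fri93,SSS97}.
Alman and Chen \cite{AC19}, and Bhangale, Harsha, Paradise and Tal
\cite{BHPT20}, construct matrices that are rigid at Razborov's parameters with
the help of an $\mathrm{NP}$ oracle. Their constructions do not apply to
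functions computable in polynomial time.

The closest earlier work is that built on Theorem~\ref{thm:flat}. A companion
preprint to \cite{OAI26}, described in \cite[Section~1]{Tom26}, derives
$\Omega(N\sqrt{\log N})$ lower bounds for linear circuits computing Fourier
transforms. Tomar extends these to other Kronecker products. From the same
hypothesis he obtains rigidity $\frac{N^2}{r}2^{\Omega(\sqrt{\log r})}$,
crediting the case of linear rank to earlier notes, and exponential lower
bounds for $\MOD_p\circ\mathrm{THR}$. That rigidity bound is $o(N^2)$ once
$r\to\infty$, so it does not reach Razborov's regime. For comparison,
Theorem~\ref{thm:main-rigidity} gives $\Omega(N^2)$ up to rank
$2^{\Omega(\sqrt{\log N})}$.

Several ideas that we use appear in those works: evaluating a tensor on a thin
rectangle, placing an auxiliary party inside it, and relating Fourier matrices
to a swap. To our knowledge, the treatment of sparse errors by a bottleneck
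network, Theorem~\ref{thm:swap}, and the consequences drawn from it are new.
The identity in Lemma~\ref{lem:identity} is familiar from quantum circuits.
The passage from rigidity to circuit lower bounds is Razborov's \cite{Raz89},
and the random self-reduction of $H_n$ is used as in \cite{AW17}.

\subsection*{Outline of the paper}

Section~\ref{sec:preliminaries} describes the circuit model and states the
theorem on flats. Section~\ref{sec:swap} proves the lower bound for the swap,
and Section~\ref{sec:rigidity} deduces rigidity. Section~\ref{sec:circuits}
gives the lower bounds for circuits, protocols and the Chopping Game.
Section~\ref{sec:future} lists open questions.

\section{Preliminaries}
\label{sec:preliminaries}

Logarithms are to base two. The all-ones matrix is $J$. We use repeatedly that
matrix rank is subadditive, is submultiplicative under entrywise products, and
does not change when the field is extended. In asymptotic statements, the depth
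$d$ and the prime $p$ are fixed and $n$ tends to infinity.

\subsection{Communication circuits}

Let $X,Y$ be finite sets. We identify a function on $X\times Y$ with its
matrix. Its \emph{randomized communication complexity} is the least $b\ge1$
such that a public-coin protocol exchanging at most $b$ bits computes it, with
error at most $1/3$ on every input. The indicator of a rectangle has complexity
at most $2$.

\begin{definition}[Communication circuits]
An $\AC[p]$ circuit on $X\times Y$ has AND, OR and $\MOD_p$ gates of fan-in at
most $m$, where $m\ge2$. Any wire may be negated at no cost. A $\MOD_p$ gate
outputs one when the sum of its inputs is not divisible by $p$. The inputs of
the circuit are Boolean functions on $X\times Y$, and its depth is the largest
number of gates on a path.
\end{definition}

A $\Sigma_d^{\cc}$ protocol of cost $c$ is such a circuit with depth $d$, fan-in
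$2^c$, rectangles as inputs, an OR gate at the output, and no $\MOD_p$ gates.
An \emph{Arthur--Merlin protocol} of cost $c$ for $f$ is a distribution over
unions of at most $2^c$ rectangles that agrees with $f$ on each input with
probability at least $2/3$.

\subsection{Tensors, wires and flats}

Let $K$ be an algebraically closed field and $P$ a finite set of
\emph{parties}. A \emph{tensor on $P$} is an element of
$\bigotimes_{u\in P}V_u$, where the $V_u$ are finite-dimensional spaces over
$K$. A party with $V_u=K$ is \emph{idle}. We write $T'\le T$ if
$T'=(\bigotimes_u g_u)T$ for some linear maps $g_u$, one for each party. The
direct sum $T\oplus T'$ and the product $T\otimes T'$ are formed party by
party. The unit tensor is
$\langle k\rangle=\sum_{i=1}^k\bigotimes_{u\in P}e_i$.

\begin{definition}[Spectral point \cite{Str88}]
A \emph{spectral point} is a map $\Phi$ from tensors on $P$ to nonnegative
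reals such that $\Phi(\langle1\rangle)=1$ and
\[
 \Phi(T\oplus T')=\Phi(T)+\Phi(T'),\qquad
 \Phi(T\otimes T')=\Phi(T)\Phi(T'),\qquad
 T'\le T\ \Longrightarrow\ \Phi(T')\le\Phi(T).
\]
\end{definition}

For distinct $u,v\in P$, the \emph{wire} $W_{uv}(D)$ is the tensor
$\sum_{i=1}^D e_i\otimes e_i$ held by $u$ and $v$, with every other party idle.
The following is the form of the theorem on flats that we need.

\begin{theorem}[Planar flats; {\cite[Theorem~1.2]{OAI26}}, see
{\cite[Hypothesis~F]{Tom26}}]
\label{thm:flat}
Let $K$ be an algebraically closed field, and let $P$ be a finite set of at
least two points in the Euclidean plane. There are a spectral point $\Phi$ for
tensors on $P$ and a number $Z>0$ such that
\[
 Z\log\Phi(W_{uv}(2))=|u-v|\qquad\text{for all distinct }u,v\in P.
\]
\end{theorem}

We apply it only to sets of six points. Given $\Phi$ and $Z$, define the
\emph{price} of a tensor to be $\pi(T)=Z\log\Phi(T)$, with $\pi(0)=-\infty$.

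\begin{lemma}[Prices]
\label{lem:prices}
\leavevmode
\begin{enumerate}[(i)]
\item If $T'\le T$, then $\pi(T')\le\pi(T)$.
\item A product of wires $\bigotimes_j W_{u_jv_j}(D_j)$ has price
$\sum_j|u_j-v_j|\log D_j$.
\item If $P$ has a spanning tree of total length $\ell$, then
$\pi(T+T')\le\max\{\pi(T),\pi(T')\}+\ell$ for all $T,T'$ in the same space.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the monotonicity of $\Phi$. For (ii), the tensor
$W_{uv}(D)^{\otimes k}$ is isomorphic to $W_{uv}(D^k)$. It therefore lies
between the $\lfloor k\log D\rfloor$-th and the $\lceil k\log D\rceil$-th
powers of $W_{uv}(2)$. Letting $k$ grow gives $\pi(W_{uv}(D))=|u-v|\log D$, and
prices add under products.

For (iii), note that $T+T'\le T\oplus T'$. Hence
$\Phi(T+T')\le2\max\{\Phi(T),\Phi(T')\}$, and it suffices to show $Z\le\ell$.
Put a wire of dimension two on each edge of the tree. Let every party project
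onto the two basis vectors in which all of its wires carry the same value. The
tree is connected, so the result is $\langle2\rangle$. By (i) and (ii),
$Z=\pi(\langle2\rangle)\le\ell$.
\end{proof}

\section{Approximating the Swap}
\label{sec:swap}

Let $E=K^N$, and let $S$ be the operator on $E\otimes E$ with
$S(e_x\otimes e_y)=e_y\otimes e_x$.

\begin{definition}[Schmidt rank]
The \emph{Schmidt rank} $\sr(A)$ of an operator $A$ on $E\otimes E$ is the
least $r$ such that $A=\sum_{i=1}^r A_i\otimes A_i'$ for some operators
$A_i,A_i'$ on $E$.
\end{definition}

Multiplying out two such sums shows that $\sr(AA')\le\sr(A)\sr(A')$. The swap
has Schmidt rank $N^2$. The next theorem says that its Schmidt rank remains
large after any perturbation whose ordinary rank is a small fraction of $N^2$.

\begin{theorem}[Approximating the swap]
\label{thm:swap}
Let $\nu=\log N$ and $24\le\lambda\le\nu$. If $S=A+B$ and
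$\rank B\le2^{-\lambda}N^2$, then
\[
 \log\sr(A)\ge\tfrac16\sqrt{\lambda\nu}.
\]
\end{theorem}

\begin{proof}
Since $S$ is invertible, $A\ne0$. Put $r=\sr(A)\ge1$ and
$D=\lfloor2^{-\lambda}N^2\rfloor\ge1$, and set
\[
 w=\tfrac12\sqrt{\lambda/\nu}\le\tfrac12 .
\]
We apply Theorem~\ref{thm:flat} to the six points
\[
 a=(0,0),\quad b=(w,0),\quad a'=(0,1),\quad b'=(w,1),\quad
 s=(\tfrac w2,\tfrac14),\quad s'=(\tfrac w2,\tfrac34).
\]
The distances that we need are
\begin{gather*}
 |a-a'|=|b-b'|=1,\qquad |a-b|=w,\qquad |s-s'|=\tfrac12,\\
 |a-b'|=|b-a'|=\sqrt{1+w^2}\ge1+\tfrac13w^2,\\
 |a-s|=|b-s|=|a'-s'|=|b'-s'|=\tfrac14\sqrt{1+4w^2}\le\tfrac14+\tfrac12w^2 .
\end{gather*}
The edges $as$, $bs$, $ss'$, $s'a'$, $s'b'$ form a spanning tree of length at
most $\frac32+2w^2\le2$.

Write $T[x',y';x,y]$ for the coefficient of $e_{x'}\otimes e_{y'}$ in
$T(e_x\otimes e_y)$. We regard an operator $T$ as the tensor with these
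entries, in which $a,b,a',b'$ hold the indices $x,y,x',y'$ respectively and
$s,s'$ are idle. This identification is linear, so $S=A+B$ as tensors. We
estimate the three prices in turn.

\emph{The swap.} The entry $S[x',y';x,y]$ is one when $y'=x$ and $x'=y$, and is
zero otherwise. Thus $S=W_{ab'}(N)\otimes W_{ba'}(N)$, and
\begin{equation}
\label{eq:price-swap}
 \pi(S)=2\nu\sqrt{1+w^2}\ge2\nu+\tfrac23\nu w^2=2\nu+\tfrac16\lambda .
\end{equation}

\emph{The part of small Schmidt rank.} Write
$A=\sum_{i=1}^rA_i\otimes A_i'$, and consider
\[
 W_{aa'}(N)\otimes W_{bb'}(N)\otimes W_{ab}(r).
\]
This tensor is the sum over $x',y',i$ of the term in which $a$ holds
$e_{x'}\otimes e_i$, $b$ holds $e_{y'}\otimes e_i$, $a'$ holds $e_{x'}$ and $b'$
holds $e_{y'}$. Let $a$ and $b$ apply the maps
\[
 e_{x'}\otimes e_i\longmapsto\sum_xA_i[x',x]\,e_x,
 \qquad
 e_{y'}\otimes e_i\longmapsto\sum_yA_i'[y',y]\,e_y .
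\]
The result has entries $\sum_iA_i[x',x]A_i'[y',y]$, so it is $A$. Therefore
\begin{equation}
\label{eq:price-A}
 \pi(A)\le2\nu+w\log r .
\end{equation}

\emph{The part of small rank.} Write
$B[x',y';x,y]=\sum_{j=1}^D\alpha_j(x',y')\beta_j(x,y)$, and consider
\[
 W_{as}(N)\otimes W_{bs}(N)\otimes W_{ss'}(D)\otimes
 W_{s'a'}(N)\otimes W_{s'b'}(N).
\]
In the term indexed by $x,y,j,x',y'$, the parties $a,b,a',b'$ hold
$e_x,e_y,e_{x'},e_{y'}$, while $s$ holds $e_x\otimes e_y\otimes e_j$ and $s'$
holds $e_j\otimes e_{x'}\otimes e_{y'}$. Let $s$ and $s'$ apply the linear
functionals
\[
 e_x\otimes e_y\otimes e_j\longmapsto\beta_j(x,y),
 \qquad
 e_j\otimes e_{x'}\otimes e_{y'}\longmapsto\alpha_j(x',y').
\]
Both parties become idle, and the result is $B$. Since $\log D\le2\nu-\lambda$,
\begin{equation}
\label{eq:price-B}
 \pi(B)\le4\left(\tfrac14+\tfrac12w^2\right)\nu+\tfrac12(2\nu-\lambda)
 =2\nu+2\nu w^2-\tfrac12\lambda=2\nu .
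\end{equation}

Now apply Lemma~\ref{lem:prices}(iii) with $\ell\le2$. By
\eqref{eq:price-swap}, \eqref{eq:price-A} and \eqref{eq:price-B},
\[
 2\nu+\tfrac16\lambda\le\pi(A+B)\le2\nu+w\log r+2 .
\]
As $\lambda\ge24$, this gives $w\log r\ge\lambda/12$. Substituting the value of
$w$ yields $\log r\ge\frac16\sqrt{\lambda\nu}$.
\end{proof}

\begin{remark}
The Euclidean metric is used twice. The crossing must cost more than two
vertical wires, and the detour through $s,s'$ must cost only a constant
multiple of that excess. In the $\ell_1$ metric both quantities have order
$w\nu$. This forces $w=O(\lambda/\nu)$, and no gain over $w\log r$ of the
present kind is available from a price that satisfies
Lemma~\ref{lem:prices}(iii) only along a single direction. It is also essential
that the price be subadditive. Averaging the logarithms of flattening ranks
over all lines in the plane gives Euclidean prices to wires, but does not
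satisfy Lemma~\ref{lem:prices}(iii).
\end{remark}

\section{Rigidity of Fourier Matrices}
\label{sec:rigidity}

Let $q$ be a prime different from the characteristic of $K$, and let
$\zeta\in K$ be a primitive $q$-th root of unity. Put $N=q^n$, and index the
basis of $E=K^N$ by $\F_q^n$. The \emph{Fourier matrix} is
$F[x,y]=\zeta^{\ip xy}$. For $q=2$ it is $H_n$.

For an $N\times N$ matrix $M$, define the diagonal operator $\Delta_M$ on
$E\otimes E$ by
\[
 \Delta_M(e_x\otimes e_y)=M[x,y]\,e_x\otimes e_y .
\]
The map $M\mapsto\Delta_M$ is linear. The rank of $\Delta_M$ is the number of
nonzero entries of $M$. If $M$ has rank one, then $\Delta_M$ is a tensor
product of two diagonal operators, so in general $\sr(\Delta_M)\le\rank M$.

\subsection{From the swap to rigidity}

\begin{lemma}
\label{lem:identity}
$\bigl((F\otimes F)\Delta_F\bigr)^3=N^3S$.
\end{lemma}

\begin{proof}
The $[x',y';x,y]$ entry of $\Delta_F(F\otimes F)\Delta_F(F\otimes F)\Delta_F$ is
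\[
 \zeta^{\ip{x'}{y'}+\ip xy}
 \sum_{u,v}\zeta^{\ip{x'}u+\ip{y'}v+\ip uv+\ip ux+\ip vy}.
\]
The sum over $v$ is $N$ when $u=-(y+y')$, and vanishes otherwise. The entry is
therefore
\[
 N\zeta^{\ip{x'}{y'}+\ip xy-\ip{x+x'}{y+y'}}
 =N\zeta^{-\ip{x'}y}\,\zeta^{-\ip{y'}x}.
\]
This is the corresponding entry of $N(\overline F\otimes\overline F)S$, where
$\overline F[x,y]=\zeta^{-\ip xy}$. Multiply on the left by $F\otimes F$ and
use $F\overline F=NI$.
\end{proof}

\begin{theorem}[Rigidity of Fourier matrices]
\label{thm:fourier}
Let $26\le\lambda\le\log N$. If a matrix $L$ over $K$ differs from $F$ in at
most $2^{-\lambda}N^2$ entries, then
$\log\rank L\ge\frac1{20}\sqrt{\lambda\log N}$.
\end{theorem}

\begin{proof}
Put $U=(F\otimes F)\Delta_F$ and $V=(F\otimes F)\Delta_L$. Then
\[
 \rank(U-V)\le2^{-\lambda}N^2
 \qquad\text{and}\qquad
 \sr(V)\le\rank L .
\]
The integer $N$ is nonzero in $K$. Let $A=N^{-3}V^3$, so that
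$\sr(A)\le(\rank L)^3$. By Lemma~\ref{lem:identity},
\[
 N^3(S-A)=U^3-V^3=(U-V)U^2+V(U-V)U+V^2(U-V).
\]
Hence $S-A$ has rank at most $3\cdot2^{-\lambda}N^2\le2^{-(\lambda-2)}N^2$.
Theorem~\ref{thm:swap}, with $\lambda-2$ in place of $\lambda$, gives
\[
 3\log\rank L\ge\tfrac16\sqrt{(\lambda-2)\log N}.
\]
Finally, $\sqrt{\lambda-2}\ge\frac9{10}\sqrt\lambda$ for $\lambda\ge26$.
\end{proof}

Taking $q=2$ and passing to the algebraic closure proves
Theorem~\ref{thm:main-rigidity}(i). Taking $q=3$ gives a Boolean matrix that is
rigid over $\F_2$.

\begin{corollary}[A rigid Boolean matrix]
\label{cor:boolean}
For $x,y\in\F_3^n$, let $M_n[x,y]$ be one if $\ip xy=0$ and zero otherwise. Let
$n\ge17$, and let $L$ be a matrix over a field of characteristic other than
three. If $L$ differs from $M_{n+1}$ in at most a $2^{-30}$ fraction of the
entries, then $\log(3\rank L)\ge\frac14\sqrt n$.
\end{corollary}

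\begin{proof}
Extend the field to its algebraic closure, and put $N=3^n$, so that
$\log N\ge26$. For $x,y\in\F_3^n$,
\[
 F[x,y]=\sum_{j\in\F_3}\zeta^j\,M_{n+1}[(x,1),(y,-j)].
\]
The three submatrices on the right are disjoint. Replacing $M_{n+1}$ by $L$
therefore gives a matrix of rank at most $3\rank L$ that differs from $F$ in at
most $2^{-30}\cdot9N^2\le2^{-26}N^2$ entries. Apply Theorem~\ref{thm:fourier}
with $\lambda=26$.
\end{proof}

\subsection{Agreement close to one half}

To reduce the error we take a majority of shifted copies of $L$. An incorrect
entry of $L$ may be any field element, so we need a majority polynomial that
tolerates such values. For odd $t$, let
\[
 Q_t(z_1,\ldots,z_t)=\sum_{I\subseteq\{1,\ldots,t\}}
 \operatorname{sgn}\!\left(|I|-\tfrac t2\right)
 \prod_{i\in I}\frac{1+z_i}2\prod_{i\notin I}\frac{1-z_i}2 .
\]
Suppose that more than half of the $z_i$ equal $1$. Every nonzero product then
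has $|I|>t/2$, and the products sum to $1$. Thus $Q_t(z)=1$, whatever the
remaining arguments are. Likewise $Q_t(z)=-1$ when more than half of the $z_i$
equal $-1$.

\begin{proof}[Proof of Theorem~\ref{thm:main-rigidity}(ii)]
Let $r=\rank L$. For $u,v\in\F_2^n$, define
\[
 L_{u,v}[x,y]=(-1)^{\ip xv+\ip uy+\ip uv}\,L[x+u,y+v].
\]
This matrix has rank $r$. It agrees with $H_n$ at $(x,y)$ exactly when $L$
agrees with $H_n$ at $(x+u,y+v)$. For fixed $(x,y)$ and uniform $(u,v)$, this
happens with probability at least $\frac12+\delta$.

Since $\delta\le\frac12$, there is an odd integer $t$ between $10/\delta^2$ and
$11/\delta^2$. Apply $Q_t$ entrywise to $t$ independent copies of $L_{u,v}$.
The polynomial is multilinear, so the resulting matrix has rank at most
$(1+r)^t$. By Hoeffding's inequality, each entry is wrong with probability at
most $e^{-2\delta^2t}\le e^{-20}<2^{-26}$. Fix the copies so that at most a
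$2^{-26}$ fraction of the entries is wrong. Part~(i) gives
\[
 t\log(1+r)\ge\tfrac1{20}\sqrt{26n}\ge\tfrac14\sqrt n ,
\]
and the claim follows from $t\le11/\delta^2$.
\end{proof}

\section{Lower Bounds for Communication Circuits}
\label{sec:circuits}

\subsection{Low-rank approximation}

The next lemma is the Razborov--Smolensky construction \cite{Raz87,Smo87} with
rank in place of degree, as in \cite{Raz89}. We include the proof in order to
track the exponent.

\begin{lemma}
\label{lem:approximation}
Fix a prime $p$, a depth $d\ge1$, and $0<\eta<1$. Let $C$ be an $\AC[p]$ circuit
on $X\times Y$ of depth $d$ and fan-in $m$, whose inputs have randomized
communication complexity at most $b$. There is a matrix over $\F_p$, of rank
$2^{O(b(\log m)^d)}$, that agrees with $C$ on at least a $1-\eta$ fraction of
$X\times Y$.
\end{lemma}

\begin{proof}
Unfold $C$ into a formula with at most $m^d$ leaves and at most $m^d$ gates. We
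replace each leaf and gate by a random matrix with entries in $\{0,1\}$.

At a leaf, repeat the protocol $O(\log m)$ times and take the majority answer,
so that the error is at most $\eta/(4m^d)$. For every outcome of the coins, the
accepted inputs form a disjoint union of $2^{O(b\log m)}$ rectangles. This
number bounds the rank.

Suppose that the inputs to a gate have been replaced by matrices
$L_1,\ldots,L_j$ of rank at most $\rho$, where $j\le m$ and $\rho\ge m$. All
products and powers below are entrywise. A negation replaces $L_i$ by $J-L_i$.
A $\MOD_p$ gate is computed exactly by $(\sum_iL_i)^{p-1}$. For an OR gate,
choose independent uniform coefficients $c_{hi}\in\F_p$ and take
\[
 J-\prod_{h=1}^k\Bigl(J-\Bigl(\sum_{i=1}^jc_{hi}L_i\Bigr)^{p-1}\Bigr).
\]
Each entry of this matrix lies in $\{0,1\}$, and equals the OR of the
corresponding entries of the $L_i$ except with probability at most $p^{-k}$.
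An AND gate is handled by De Morgan's law. In every case the new rank is at
most $(4m\rho)^{pk}=\rho^{O(k)}$.

At the output gate, choose a constant $k$ with $p^{-k}\le\eta/2$. At every
other gate, choose $k=O(\log m)$ with $p^{-k}\le\eta/(4m^d)$. The logarithm of
the rank bound is $O(b\log m)$ at the leaves. It grows by a factor $O(\log m)$
at each of at most $d-1$ layers, and by a constant factor at the output. By the
union bound, each entry of the final matrix is wrong with probability at most
$\eta$. Some outcome of the random choices therefore has the required
agreement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main-circuits}]
Apply Lemma~\ref{lem:approximation} with $\eta=1/15$. The resulting matrix $L$
agrees with $\IP_n$ on at least three fifths of the entries. Since $p$ is odd,
we may apply Theorem~\ref{thm:main-rigidity}(ii) over $\F_p$ to $J-2L$, with
$\delta=1/10$. This gives $\log(2+\rank L)\ge\sqrt n/5000$, and hence
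$b(\log m)^d=\Omega(\sqrt n)$. For a $\Sigma_d^{\cc}$ protocol of cost $c$, take
$p=3$, $b=2$ and $m=2^c$.
\end{proof}

For $p=2$, use Lemma~\ref{lem:approximation} with $\eta=2^{-30}$ together with
Corollary~\ref{cor:boolean}. The same bound $b(\log m)^d=\Omega(\sqrt n)$ then
holds for $\AC[2]$ circuits that compute $M_n$.

\subsection{Arthur--Merlin protocols and threshold gates}

\begin{corollary}[Arthur--Merlin communication]
Every Arthur--Merlin protocol for $\IP_n$ has cost $\Omega(\sqrt n)$.
\end{corollary}

\begin{proof}
Let the cost be $c$. By averaging, some union of at most $2^c$ rectangles agrees
with $\IP_n$ on two thirds of the inputs. Apply Theorem~\ref{thm:main-circuits}
with $d=1$.
\end{proof}

\begin{corollary}[Symmetric and threshold gates]
Fix $d\ge1$ and an odd prime $p$. Consider a depth-$d$ $\AC[p]$ circuit whose
inputs are symmetric functions of sets of literals, or linear threshold
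functions with arbitrary real weights. If it agrees with $\IP_n$ on two thirds
of the inputs, then its fan-in is at least $2^{n^{1/(2d)-o(1)}}$.
\end{corollary}

\begin{proof}
A symmetric function is computed with $O(\log n)$ bits of communication: one
player sends the number of true literals on her side. A linear threshold
function has randomized communication complexity polylogarithmic in $n$
\cite{Nis93}. Thus Theorem~\ref{thm:main-circuits} applies with $b=n^{o(1)}$.
\end{proof}

\subsection{The Chopping Game with rectangles}

The Chopping Game of \cite{KR26} has a parameter $m$ and is played on ordered
pairs $(A,B)$ of sets of inputs. In one round, Spoiler selects $A'\subseteq A$
with $|A'|\ge|A|/m$, Duplicator selects any $B'\subseteq B$, and the position
becomes $(B',A')$. Spoiler wins once a literal or a constant separates the two
sets. In the \emph{Rectangle Chopping Game}, the inputs are pairs $(x,y)$, and
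Spoiler wins once a rectangle or its complement separates the two sets. A
$\Sigma_d^{\cc}$ protocol of cost $\log m$ gives a $d$-round winning strategy
in this game, by the largest-part argument of \cite{KR26}.

We use the following approximation theorem.

\begin{theorem}[Karde\c{s}--Rossman {\cite[Theorem~3.4]{KR26}}]
\label{thm:KR}
Let $d\ge1$ and $m\ge2$. Suppose that Spoiler wins the Chopping Game in $d$
rounds from a pair $(A,B)$ of nonempty subsets of a Boolean cube. Then some
$\AC$ formula of depth at most $d-1$ and fan-in $O(m\log m)$ accepts at least a
$1/(2m)$ fraction of $A$ and at most an $m^{-10}$ fraction of $B$.
\end{theorem}

\begin{corollary}[Rectangle Chopping Game]
Fix $d\ge1$, and let $A,B$ be the sets $\IP_n^{-1}(1)$ and $\IP_n^{-1}(0)$ in
either order. If Spoiler wins the Rectangle Chopping Game from $(A,B)$ in $d$
rounds, then $m=2^{\Omega(n^{1/(2d)})}$.
\end{corollary}

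\begin{proof}
We may assume that $n\ge8$ and $m\le2^{n/2}$. Map each pair $(x,y)$ to the list
of its values under all rectangle indicators. This map is injective, and it
turns the Rectangle Chopping Game into the ordinary one. Theorem~\ref{thm:KR}
therefore supplies a formula $G$ over rectangles, with the stated depth, fan-in
and acceptance probabilities.

The group $\mathrm{GL}_n(\F_2)$ acts by $(x,y)\mapsto(gx,(g^{\mathsf T})^{-1}y)$.
This action preserves $\IP_n$ and sends rectangles to rectangles. The pairs
with $x\ne0$ and $y\ne0$ form two orbits, one in $A$ and one in $B$. Each orbit
omits at most a $2^{2-n}\le1/(4m)$ fraction of its side. Hence $G$ accepts at
least a $1/(4m)$ fraction of the orbit in $A$, and at most a $2m^{-10}$
fraction of the orbit in $B$.

Take the OR of $8m$ copies of $G$, each composed with an independent uniform
group element. It rejects a given point of the first orbit with probability at
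most $e^{-2}$. It accepts a given point of the second with probability at most
$16m^{-9}\le1/32$. Some choice of the group elements thus gives a circuit that
computes the indicator of $A$ on all but an $e^{-2}+2^{1-n}<1/3$ fraction of
the inputs. This circuit has depth at most $d$ and fan-in $O(m\log m)$. Apply
Theorem~\ref{thm:main-circuits} to the circuit or to its negation.
\end{proof}

\section{Future Directions}
\label{sec:future}

The first task is to find a direct proof of Theorem~\ref{thm:swap}. It is a
statement about two kinds of rank of a single operator, and it is the only
place where we use Theorem~\ref{thm:flat}. A much weaker bound would already
separate $\mathrm{PH}^{\cc}$ from $\mathrm{PSPACE}^{\cc}$. It would be enough
to show, over one field of odd positive characteristic and for one constant
$\lambda$, that $\log\sr(A)$ exceeds every fixed power of $\log\log N$.

There is also a quantitative gap. The usual circuits for parity give
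$\Sigma_d^{\cc}$ protocols of cost $O(n^{1/d})$ for $\IP_n$, while our lower
bound is $\Omega(n^{1/(2d)})$. The same loss of a square root occurs in the
polynomial-approximation proof for parity. The upper bound of \cite{AW17} shows
that a stronger rigidity bound for $H_n$ cannot remove it. An explicit
Duplicator strategy for the Rectangle Chopping Game, in the spirit of
\cite{Kor26}, might do so.

Finally, low-rank approximation treats all levels of the hierarchy alike, so
our argument does not separate $\Sigma_2^{\cc}$ from $\Pi_2^{\cc}$. Nor does it
apply to matrices that agree with $H_n$ only in sign. A version of
Theorem~\ref{thm:main-rigidity} for sign-rank would give superpolynomial lower
bounds for depth-two threshold circuits with arbitrary weights \cite{AW17}.

\begin{thebibliography}{GRSS23}

\bibitem[AW09]{AW09}
Scott Aaronson and Avi Wigderson.
\newblock Algebrization: A new barrier in complexity theory.
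\newblock {\em ACM Transactions on Computation Theory}, 1(1), 2009.

\bibitem[AC19]{AC19}
Josh Alman and Lijie Chen.
\newblock Efficient construction of rigid matrices using an NP oracle.
\newblock In {\em FOCS}, 2019.

\bibitem[AW17]{AW17}
Josh Alman and Ryan Williams.
\newblock Probabilistic rank and matrix rigidity.
\newblock In {\em STOC}, 2017.

\bibitem[BFS86]{BFS86}
L\'aszl\'o Babai, Peter Frankl, and Janos Simon.
\newblock Complexity classes in communication complexity theory.
\newblock In {\em FOCS}, 1986.

\bibitem[BHPT20]{BHPT20}
Amey Bhangale, Prahladh Harsha, Orr Paradise, and Avishay Tal.
\newblock Rigid matrices from rectangular PCPs.
\newblock In {\em FOCS}, 2020.

\bibitem[Fri93]{Fri93}
Joel Friedman.
\newblock A note on matrix rigidity.
\newblock {\em Combinatorica}, 13(2):235--239, 1993.

\bibitem[GPW18]{GPW18}
Mika G\"o\"os, Toniann Pitassi, and Thomas Watson.
\newblock The landscape of communication complexity classes.
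\newblock {\em Computational Complexity}, 27(2):245--304, 2018.

\bibitem[GRSS23]{GRSS23}
Mika G\"o\"os, Artur Riazanov, Anastasia Sofronova, and Dmitry Sokolov.
\newblock Top-down lower bounds for depth-four circuits.
\newblock In {\em FOCS}, 2023.

\bibitem[H{\aa}s86]{Has86}
Johan H{\aa}stad.
\newblock Almost optimal lower bounds for small depth circuits.
\newblock In {\em STOC}, 1986.

\bibitem[KR26]{KR26}
G\"ulce Karde\c{s} and Benjamin Rossman.
\newblock On top-down and local lower bounds for $\AC$ circuits.
\newblock arXiv:2609.01759, 2026.

\bibitem[Kor26]{Kor26}
Oliver Korten.
\newblock Top-down lower bounds for all depths.
\newblock arXiv:2609.38677, 2026.

\bibitem[Nis93]{Nis93}
Noam Nisan.
\newblock The communication complexity of threshold gates.
\newblock In {\em Combinatorics, Paul Erd\H{o}s is Eighty}, volume 1, 1993.

\bibitem[Ope26]{OAI26}
OpenAI.
\newblock Euclidean geometry in the asymptotic spectrum of tensors.
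\newblock Preprint, 2026. Quoted here from \cite{Tom26}.

\bibitem[Raz87]{Raz87}
Alexander A. Razborov.
\newblock Lower bounds on the size of bounded depth circuits over a complete
basis with logical addition.
\newblock {\em Mathematical Notes}, 41(4):333--338, 1987.

\bibitem[Raz89]{Raz89}
Alexander A. Razborov.
\newblock On rigid matrices.
\newblock Manuscript, in Russian, 1989.

\bibitem[SSS97]{SSS97}
M. Amin Shokrollahi, Daniel A. Spielman, and Volker Stemann.
\newblock A remark on matrix rigidity.
\newblock {\em Information Processing Letters}, 64(6):283--285, 1997.

\bibitem[Smo87]{Smo87}
Roman Smolensky.
\newblock Algebraic methods in the theory of lower bounds for Boolean circuit
complexity.
\newblock In {\em STOC}, 1987.

\bibitem[Str88]{Str88}
Volker Strassen.
\newblock The asymptotic spectrum of tensors.
\newblock {\em Journal f\"ur die reine und angewandte Mathematik},
384:102--152, 1988.

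\bibitem[Tom26]{Tom26}
Tejasvi Singh Tomar.
\newblock Lower bounds for inner product and Kronecker powers: composite
moduli, threshold gates, and linear circuits of every depth.
\newblock arXiv:2612.00720, 2026.

\bibitem[Wun12]{Wun12}
Henning Wunderlich.
\newblock On a theorem of Razborov.
\newblock {\em Computational Complexity}, 21(3):431--477, 2012.

\end{thebibliography}
\end{document}
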